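\documentclass[aps,onecolumn,notitlepage]{revtex4}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\def\R{\mathbb R}
\def\Sm{\mathcal S}
\def\E{\mathcal E}
\def\N{\mathcal N}
\def\Hh{\mathsf H}
\def\M{\mathsf M}
\def\bS{\boldsymbol S}
\def\bJ{\boldsymbol J}
\def\be{\boldsymbol e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Ferromagnetic Ordering of Energy Levels in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that on every box in $\mathbb Z^d$, with free or periodic boundary conditions, the lowest energy of the XXX Heisenberg ferromagnet at total spin $S$ is strictly decreasing in $S$, once $S$ exceeds a constant that depends only on $d$ and on the magnitude of the spins. This establishes the ordering conjectured by Nachtergaele and Starr for lattices of any dimension, apart from a bounded number of levels. Some exception is unavoidable. For spin $1/2$ on long periodic boxes we compute the energies at small total spin and show that the ordering of consecutive levels fails exactly once, between the singlet and the triplet.
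\end{abstract}
\maketitle

\section{Introduction and main result}

The theorem of Lieb and Mattis \cite{LM} orders the energy levels of a Heisenberg antiferromagnet on a balanced bipartite graph: the lowest energy at total spin $S$ increases with $S$. For a ferromagnet one expects it to decrease. This property, called ferromagnetic ordering of energy levels (FOEL), was proved for the open spin-$\frac12$ chain in \cite{NSS}. Nachtergaele and Starr \cite{NS} proved it for open chains with arbitrary spins and arbitrary positive couplings. They conjectured it for all finite graphs, and in particular for lattices of any dimension.

Here we prove the conjecture for lattices, for all total spins above a threshold that does not depend on the size or shape of the system. We also show that with periodic boundary conditions the threshold cannot be removed, in any dimension.

Let $\Lambda\subset\mathbb Z^d$ be a box with sides $L=L_1\geq L_2\geq\dots\geq L_d\geq1$ and $N$ sites, each carrying a spin $s\in\{\frac12,1,\frac32,\dots\}$. The bonds $b$ are the pairs of nearest neighbors, with either free or periodic boundary conditions. (A side of length at most $2$ gets no extra bond.) The Hamiltonian is
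\begin{equation}
H=\sum_b h_b,\qquad h_{xy}=s^2-\bS_x\cdot\bS_y\geq0 .
\end{equation}
The largest total spin is $\Sm=sN$. The letters $S,S'$ always denote values of the total spin that occur, and $E(S)$ is the lowest eigenvalue of $H$ at total spin $S$.

\begin{thm}\label{thm:main}
There are $S_0$ and $c>0$, depending only on $d$ and $s$, such that the following holds for every box, with free or periodic boundary conditions. If $S\geq S_0$, then $E(S')>E(S)$ for all $S'<S$. Moreover,
\begin{equation}\label{gap}
E(S)-E(S+1)\geq \frac{cS}{NL^2}\qquad(S_0\leq S<\Sm).
\end{equation}
\end{thm}

The earlier results for $d\geq2$ concern spins close to $\Sm$, or give the energies only up to constant factors. For $s=\frac12$ and any connected graph, Caputo, Liggett and Richthammer \cite{CLR} proved that the first excited level occurs at spin $\Sm-1$. For $s=\frac12$ on free cubes, Nachtergaele, Spitzer and Starr \cite{NSS2} proved the ordering at spin $\Sm-n$ for fixed $n$ and $L\geq L_0(n)$. Correggi, Giuliani and Seiringer \cite{CGS} proved $E(\Sm-n)\geq cn/L^2$ on cubes. Alon \cite{Alon} recently obtained a bound of this kind for spin $\frac12$ on all weighted graphs. Theorem \ref{thm:main} gives the exact ordering for all but a bounded number of the roughly $sN$ levels.

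On the negative side, Spitzer, Starr and Tran \cite{SST} found $E(0)<E(1)$ for spin $\frac12$ on small even rings. Heson, Starr and Thornton \cite{HST} checked this numerically up to length $20$ and conjectured it for all even lengths above $4$. Our second result proves their conjecture for large rings and extends it to every dimension.

\begin{thm}\label{thm:tower}
Let $s=\frac12$, take periodic boundary conditions, fix $L_2,\dots,L_d$, and let $L\to\infty$ through even integers. For every fixed integer $S\geq0$,
\begin{equation}\label{tower}
E(S)-E(0)=\frac{2\pi^2}{NL^2}\,\bigl(2S-S^2+o(1)\bigr).
\end{equation}
Together with Theorem \ref{thm:main}, this gives, for all large even $L$,
$$
E(0)<E(1),\qquad E(1)>E(2)>\dots>E(N/2).
$$
\end{thm}

Thus FOEL fails on some periodic boxes all of whose sides are arbitrarily large, and the order of magnitude in (\ref{gap}) is sharp. For the ring, the term $-S^2$ was predicted by Sutherland \cite{Suth} and by Dhar and Shastry \cite{DS}. The term $2S$ is consistent with the one-loop Bethe Ansatz calculation in \cite{BTZ}.

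The differences in (\ref{gap}) can be as small as $N^{-2}$ times the energies themselves, so we do not try to compute $E(S)$. The main step is to show instead that $E(S)$ has no local minimum away from $\Sm$. A local minimum would produce, in the limit of large boxes, a stable harmonic map into the sphere that also minimizes the Dirichlet energy at fixed magnetization. We prove that a box or a torus carries no such map except the constants.

\section{The Proof}

We write $C$ and $c$ for positive constants that depend only on $d$, $s$ and parameters fixed earlier. Let $\bJ=\sum_x\bS_x$, and put
$$
\E=\frac{2L^2}{s^2N}H,\qquad \E(S)=\frac{2L^2}{s^2N}E(S),\qquad D(S)=\E(S)-\E(S+1).
$$

\begin{thm}\label{thm:steps}
There are $\delta,c,c',C>0$ and positive integers $t,S_1,L_0$, depending only on $d$ and $s$, such that for $L\geq L_0$:

(a) $D(S)\geq c/N$ if $(1-\delta)\Sm<S<\Sm$.

(b) $D(S)\geq cD(S-1)-C/N^2$ if $S_1\leq S\leq(1-\delta)\Sm$ and $D(S-1)\geq0$.

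(c) If $S_1\leq S\leq(1-\delta)\Sm$, then the minimum of $\E(S')+c'S'(S'+1)/\Sm^2$ over $S'\leq S+t$ is not attained at any $S'\leq S$.
\end{thm}

We first deduce Theorem \ref{thm:main}.

{\em Proof of Theorem \ref{thm:main}.}
Boxes with bounded $L$ have bounded $\Sm$ and are dealt with by enlarging $S_0$. So let $L$ be large and $S_1+t\leq S\leq(1-\delta)\Sm$. Apply (c) to $S-t+1$. The function in (c) must decrease in one of the steps $S'\to S'+1$ with $S-t<S'\leq S$, and there $D(S')\geq2c'(S'+1)/\Sm^2$. Fewer than $t$ applications of (b) lead from $S'$ to $S$. If $S$ is at least a suitable constant $S_2$, all intermediate differences are positive and we get $D(S)\geq cS/N^2$, with a new $c$. Together with (a), this is (\ref{gap}).

Now apply (c) to the smallest spin $S_3\geq S_2$. We obtain $S''\in(S_3,S_3+t]$ with $\E(S'')<\E(S')$ for all $S'\leq S_3$. Hence $S_0=S_2+t+1$ has the required property. \qed

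\medskip
{\em Three estimates.}
Let $O$ be an operator that is odd under the exchange of the spins at $x$ and $y$. The kernel of $h_{xy}$ consists of symmetric vectors, so $O$ has no matrix elements within it. Therefore
\begin{equation}\label{odd}
|\ip{\phi}{O\psi}|\leq C\|O\|\bigl(\|h_{xy}^{1/2}\phi\|\,\|\psi\|+\|\phi\|\,\|h_{xy}^{1/2}\psi\|\bigr).
\end{equation}

Next, for any partition of $\Lambda$ into boxes $B$ with sides at most $2\eta L$,
\begin{equation}\label{path}
\sum_B\frac1{|B|}\sum_{x\neq y\in B}h_{xy}\leq C\eta^2L^2H .
\end{equation}
This is the standard path estimate \cite{DSC,CGS}. Write each spin as the symmetric part of $2s$ spins $\frac12$. Then $\ip\psi{h_{xy}\psi}=s^2\|(1-T_{xy})\psi\|^2$, where $T_{xy}$ exchanges the first constituents at $x$ and $y$. Factor $T_{xy}$ into exchanges along a path that changes one coordinate at a time. The paths have length at most $C\eta L$, and each bond is used by at most $C\eta L|B|$ of them. The Cauchy-Schwarz inequality gives (\ref{path}).

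For the third estimate, let $n_x=s-S^3_x$, $\N=\sum_xn_x$ and $a_f=\sum_xf_xS^+_x$. Let $f$ run through the orthonormal eigenfunctions of the graph Laplacian that are products of sines and cosines, with eigenvalues $\mu_f$. For every $\epsilon>0$ there is $C_\epsilon$ such that, for large $L$,
\begin{equation}\label{low}
\N\leq\sum_xS^-_xS^+_x\leq\sum_{\mu_f\leq C_\epsilon/L^2}a_f^*a_f+\epsilon(L^2H+\N)+C_\epsilon\frac{\N^2}N .
\end{equation}
The first inequality follows from $S_x^-S_x^+=n_x(2s+1-n_x)$. For the second, cut the sides into intervals of length between $\eta L$ and $2\eta L$, leaving shorter sides uncut. Let $g_B$ be the normalized indicator of a block. Then
$$
\sum_{x\in B}S_x^-S_x^+-a_{g_B}^*a_{g_B}=\frac1{2|B|}\sum_{x\neq y\in B}(S_x^+-S_y^+)^*(S_x^+-S_y^+)\leq\frac C{|B|}\sum_{x\neq y\in B}(h_{xy}+n_xn_y).
$$
The inequality holds because the kernel of $h_{xy}+n_xn_y$ consists of the symmetric vectors with $n_x+n_y\leq1$, and $S^+_x-S^+_y$ annihilates them. Sum over $B$ and use (\ref{path}) with small $\eta$. It remains to replace the $g_B$ by low modes. The positive form $g\mapsto\|a_g\psi\|^2$ has trace at most $2s\langle\N\rangle$. By the decay of the Fourier coefficients of an interval, the span of the $g_B$ lies as close as we wish to the span of the modes in (\ref{low}) when $C_\epsilon$ is large. This proves (\ref{low}). The number of these modes is bounded in terms of $\epsilon$, and each satisfies $|f_x-f_y|\leq C/(L\sqrt N)$ on bonds, with $C=C(\epsilon)$.

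\medskip
{\em Proof of Theorem \ref{thm:steps}(a).}
Let $S=\Sm-n$ with $1\leq n\leq\Sm/8$. We first show that
\begin{equation}\label{apriori}
E(S)\leq Cn/L^2 .
\end{equation}
Divide $\Lambda$ into layers according to $j=x_1$ in the free case, and $j=\mathrm{dist}(x_1,L\mathbb Z)$ in the periodic case. The compression of $H$ to the subspace where every layer has maximal spin is an open ferromagnetic chain. By the theorem of \cite{NS}, every vector in this subspace with total spin at most $S$ has energy at least $E(S)$.

Take the product state in which layer $j$ points in the direction with polar angle $\alpha\leq\pi/2$ and azimuth $4\pi j/L$, where $\Sm\sin^2\alpha=8n$. Its energy is at most $Cn/L^2$. Let $n'$ be $\Sm$ minus the total spin, regarded as a random variable in this state. For large $L$ we have $\langle\Sm(\Sm+1)-\bJ^2\rangle\geq\frac34\Sm^2\sin^2\alpha$, so $\langle n'\rangle\geq2n$. Also $0\leq n'\leq\N$, and $\N$ is binomial with mean at most $8n$, so $\langle n'^2\rangle\leq72n^2$. Hence $n'\geq n$ with probability at least $1/72$, which gives (\ref{apriori}).

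Let $\psi$ be a normalized highest weight vector of spin $S$ and energy $E=E(S)$, so that $\N\psi=n\psi$. Choose $\epsilon$ small in (\ref{low}), and then let $n\leq\delta\Sm$ with $\delta$ small. By (\ref{apriori}), one of the modes in (\ref{low}) satisfies $\|a_f\psi\|^2\geq cn$. It is not constant, since $J^+\psi=0$. Hence $\mu_f\geq c/L^2$. The vector $\phi=a_f\psi$ is a highest weight vector of spin $S+1$, with $\|\phi\|^2\leq2sn$. A calculation gives
$$
[H,a_f]=-s\mu_fa_f+\sum_{b=\{x,y\}}(f_x-f_y)W_b,\qquad W_b=S^+_xn_y-S^+_yn_x .
$$
The operator $W_b$ is odd, and $W_b=Q_bW_bQ_b$, where $Q_b$ projects onto $n_x+n_y\geq1$. Since $\sum_bQ_b\leq C\N$, (\ref{odd}) yields
$$
\bigl|\ip\phi{(H-E+s\mu_f)\phi}\bigr|\leq\frac CL\sqrt{\frac nN}\,\bigl(\|H^{1/2}\phi\|+\sqrt{nE}\bigr).
$$
With (\ref{apriori}), this first gives $\|H^{1/2}\phi\|\leq Cn/L$, and then
$$
E(S+1)\leq E-s\mu_f+CL^{-2}\sqrt{n/N}.
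$$
Decreasing $\delta$ proves (a). \qed

\medskip
{\em The classical limit.}
Consider a sequence of boxes with $L\to\infty$. Passing to a subsequence, $L_i/L\to\ell_i$. Let $\Omega$ be the box, or in the periodic case the torus, whose sides are the nonzero $\ell_i$. Integrals over $\Omega$ are normalized to total mass one. A site $x$ corresponds to the point $\hat x=(\ell_ix_i/L_i)$ of $\Omega$. For $u\in H^1(\Omega;S^2)$ put
$$
I(u)=\int|\nabla u|^2,\qquad \bar u=\int u .
$$
For smooth $\xi:\Omega\to\R^3$ let $A(\xi)=\Sm^{-1}\sum_x\xi(\hat x)\cdot\bS_x$. A polynomial in these operators is also read as a function of $u$, with $A(\xi)$ replaced by $\int\xi\cdot u$.

On operators, let $\delta_\xi=i\Sm[A(\xi),\,\cdot\,]$, so that $\delta_\xi\bS_x=\xi(\hat x)\times\bS_x$. On functions of $u$, let $\delta_\xi$ be the derivative along $u\mapsto e^{\tau\xi\times}u$ at $\tau=0$. Then
\begin{equation}\label{var}
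\delta_\xi I=2\int\nabla\xi\cdot(u\times\nabla u),\qquad
\delta_\xi^2I=2\int\bigl(|\nabla\xi\times u|^2-(\xi\times\nabla\xi)\cdot(u\times\nabla u)\bigr).
\end{equation}
Similarly, $\delta_\xi h_{xy}=(\xi(\hat y)-\xi(\hat x))\cdot(\bS_x\times\bS_y)$, which is odd. By (\ref{odd}),
\begin{equation}\label{comm}
\|[\E,A]\|\leq C,\qquad|\ip\phi{[\E,A]\psi}|\leq\frac CN\bigl(\|\E^{1/2}\phi\|\,\|\psi\|+\|\phi\|\,\|\E^{1/2}\psi\|\bigr).
\end{equation}
These bounds use only that the coefficients of $A$ change by at most $C/L$ across each bond.

\begin{lem}\label{lem:limit}
Let $\psi$ be normalized eigenvectors of $\E$ whose eigenvalues converge to $\bar\E<\infty$. Along a subsequence there is a probability measure $\nu$ on $\{u\in H^1(\Omega;S^2):I(u)\leq\bar\E\}$ such that, for all polynomials $F,G$ in the $A(\xi)$,
$$
\ip{F\psi}{Z\,G\psi}\to\int\bar F\,z\,G\,d\nu
$$
for $(Z,z)=(1,1)$, $(\delta_\xi\E,\delta_\xi I)$ and $(\delta_{\xi'}\delta_\xi\E,\delta_{\xi'}\delta_\xi I)$.
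\end{lem}

{\em Proof.}
The $A(\xi)$ commute up to $O(1/N)$, and $\|A(\xi)\|\leq\int|\xi|+o(1)$. So along a subsequence their moments converge to those of a probability measure $\nu$ on the weakly compact set $\{u:|u|\leq1\}$. By (\ref{comm}),
\begin{equation}\label{Fen}
\ip{F\psi}{\E F\psi}=\bar\E\|F\psi\|^2+o(1).
\end{equation}
Summation by parts and (\ref{odd}), applied to $\bS_y-\bS_x$, give $|\int|F|^2(\int\partial_i\xi\cdot u)\,d\nu|\leq C\|\xi\|_2\int|F|^2d\nu$ for compactly supported $\xi$. Since $F$ is arbitrary, $\nu$ is carried by a bounded subset of $H^1$.

For a direction $i$ with $\ell_i>0$, and $y=x+\be_i$, define
$$
X_i(\zeta)=\frac L{s^2N}\sum_x\zeta(\hat x)\cdot(\bS_x\times\bS_y),\qquad
Y_i(\varphi)=\frac1{s^2N}\sum_{x,a,c}\varphi_{ac}(\hat x)S^a_xS^c_y .
$$
We claim that, between $F\psi$ and $G\psi$, these converge to $\int\zeta\cdot(u\times\partial_iu)$ and $\int\sum\varphi_{ac}u^au^c$. The argument is a version of the two-block estimate of \cite{GPV}. Partition $\Omega$ into boxes of side at most $\eta$. Let $\bar\bS$ and $u_\eta$ denote averages over the corresponding blocks.

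In $Y_i$, replace $\bS_y$ by $\bar\bS$. By (\ref{odd}), (\ref{path}) and (\ref{Fen}), the error is $O(\eta)+o(1)$. The result is a polynomial in the $A(\xi)$ with piecewise smooth $\xi$, and its limit is $\int\sum\varphi_{ac}u^au_\eta^c$. Letting $\eta\to0$ proves the claim for $Y_i$. Taking $\varphi_{ac}=\delta_{ac}$ shows that $\int|u|^2=1$, and hence that $|u|=1$, $\nu$-almost surely.

For $X_i$, let $x,y,z$ be distinct sites, and let $O$ be a component of
$$
\bS_x\times\bS_y-\bS_z\times(\bS_y-\bS_x)=\bS_x\times\bS_y+\bS_y\times\bS_z+\bS_z\times\bS_x .
$$
This is a totally antisymmetric vector operator. It maps the three-site space of spin $3s$ to antisymmetric vectors of spin at least $3s-1$, and there are none. So $O$ annihilates the kernel of $h_{xy}+h_{yz}$. It is also odd under the exchange of $x$ and $y$. Hence
$$
|\ip\phi{O\phi'}|\leq C\|h_{xy}^{1/2}\phi\|\,\|(h_{xy}+h_{yz})^{1/2}\phi'\|+(\phi\leftrightarrow\phi').
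$$
Suppose that $\zeta$ vanishes near the faces of the blocks, and average over $z$ in the block of the bond. By (\ref{path}), we may replace $\bS_x\times\bS_y$ by $\bar\bS\times(\bS_y-\bS_x)$ with error $O(\eta\|\zeta\|_\infty)+o(1)$. The terms $z=x,y$ add an odd operator of norm $O(1/|B|)$, which is negligible by (\ref{odd}). After summation by parts we again have a polynomial in the $A(\xi)$, with limit $\int\zeta\cdot(u_\eta\times\partial_iu)$. By (\ref{odd}), the matrix elements of $X_i(\zeta)$ are at most $C\|\zeta\|_2+o(1)$. So the condition on the faces can be removed, and $\eta\to0$ proves the claim.

The derivation $\delta_\xi$ acts on $S_x^aS_y^c$ just as it acts on $u^a(\hat x)u^c(\hat y)$. By Taylor's formula, $\delta_\xi\E$ and $\delta_{\xi'}\delta_\xi\E$ are therefore sums of operators $X_i$ and $Y_i$ whose coefficients converge uniformly to those of the classical expressions. This gives the stated limits.

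Finally, $h_{xy}$ stays nonnegative when $\bS_y$ is rotated by $e^{-\zeta_i(\hat x)\times/L}$. Expand to second order in $1/L$, sum over the bonds, and take the expectation in $F\psi$. Since $F$ is arbitrary,
$$
\bar\E\geq\sum_i\int\bigl(2\zeta_i\cdot(u\times\partial_iu)-|\zeta_i\times u|^2\bigr)
$$
almost surely. The supremum over a countable dense set of $\zeta$ is at least $I(u)$. \qed

\medskip
If the vectors $\psi$ have total spin $S$ with $S/\Sm\to m$, then $|\bar u|=m$ almost surely, because $\bJ^2/\Sm^2=\sum_aA(\be_a)^2$. Let
$$
I_*(m)=\inf\{I(v):|\bar v|=m\}.
$$
The cone $v=(\sqrt{1-m^2}\cos2\pi x_1,\sqrt{1-m^2}\sin2\pi x_1,m)$ shows that $I_*(m)\leq4\pi^2(1-m^2)<40$.

\medskip
{\em Proof of Theorem \ref{thm:steps}(b).}
Suppose that $L$ is large, $S\leq(1-\delta/2)\Sm$ and $\E(S)\leq41$. Let $\psi$ be a normalized highest weight vector of spin $S$ and energy $\E(S)$. We claim that there is a real function $f$ on $\Lambda$, with $|f|\leq1$ and $|f_x-f_y|\leq C/L$ on bonds, such that the vector operator $\boldsymbol A=\Sm^{-1}\sum_xf_x\bS_x$ satisfies $\|A^+\psi\|\geq c$.

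If not, Lemma \ref{lem:limit}, applied to a sequence of counterexamples, gives a measure with $\int f(u^1+iu^2)=0$ almost surely for all smooth $f$. Then $u$ takes only the values $\pm\be_3$. Being in $H^1$, it is constant, which contradicts $|\bar u|\leq1-\delta/2$.

The vector $v=A^+\psi$ has spin $S+1$. Decompose $w=A^-\psi=w_-+w_0+w_+$ into parts of spin $S-1$, $S$ and $S+1$. We have $\|w\|^2=\|v\|^2+O(1/N)$. From $J^+w=2A^3\psi$ we get
$$
2S\|w_0\|^2+(4S+2)\|w_+\|^2\leq4 .
$$
So there is a constant $S_1$ such that $\|w_-\|\geq c$ for $S\geq S_1$.

Put $\Delta=\E-\E(S)$. By (\ref{comm}), $\ip v{\Delta v}$ and $\ip w{\Delta w}$ are $O(1/N)$. So is $\ip{w_+}{\Delta w_+}$, because by the Wigner-Eckart theorem $w_+$ lies in the multiplet of $v$. Since $\ip{w_0}{\Delta w_0}\geq0$, we obtain
\begin{equation}\label{lip}
\E(S+1)\leq\E(S)+C/N,\qquad\text{and}\qquad\E(S-1)\leq\E(S)+C/N\ \text{ if }S\geq S_1 .
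\end{equation}
Next we use a double commutator, as in the theory of low-lying states \cite{KT}:
$$
\ip v{\Delta v}+\ip w{\Delta w}=\sum_{a=1,2}\ip\psi{[A^a,[\E,A^a]]\psi}\leq C/N^2 .
$$
The bound holds because $h_{xy}$ commutes with $S^a_x+S^a_y$, so that each bond carries a factor $(f_x-f_y)^2$. It follows that
$$
D(S)\bigl(\|v\|^2+\|w_+\|^2\bigr)\geq D(S-1)\|w_-\|^2-C/N^2 .
$$

This proves (b), once we know that $\E(S)\leq41$ in the range considered there. We show more. Along any sequence of boxes as above,
\begin{equation}\label{upper}
\limsup\E(S)\leq I_*(m)\qquad\text{if }S\geq S_1\text{ and }S/\Sm\to m\leq1-\delta .
\end{equation}
Take $v\in H^1(\Omega;S^2)$ with $|\bar v|=m$ and $I(v)<40$, and extend it by reflection or periodicity. Consider the product state with directions $v(\hat x+y)$, where $y$ lies in one lattice cell. On average over $y$, its energy $\langle\E\rangle$ is at most $I(v)+o(1)$, and its mean direction tends to $\bar v$ in $L^1(dy)$. For suitable $y$ both statements hold without averaging. The variance of $\bJ/\Sm$ in a product state is $O(1/N)$. Hence there is $S'$ with $S'/\Sm\to m$ and $\E(S')\leq I(v)+o(1)$. Now go from $S'$ to $S$ in $o(N)$ steps of (\ref{lip}). The energy stays below $41$ along the way, and (\ref{upper}) follows. \qed

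\medskip
The last part of Theorem \ref{thm:steps} rests on the following classical fact, which we prove afterwards.

\begin{lem}\label{lem:unstable}
Let $m<1$, and let $u\in H^1(\Omega;S^2)$ satisfy $|\bar u|=m$ and $I(u)=I_*(m)$. Then there is a smooth $\xi$ with $\delta_\xi I(u)\neq0$ or $\delta_\xi^2I(u)<0$.
\end{lem}

{\em Proof of Theorem \ref{thm:steps}(c).}
Suppose that (c) fails for all choices of $c'$, $t$ and $L_0$. Then it fails along a sequence with $c'\to0$, $t\to\infty$ and $L/t\to\infty$. Let $S_*\leq S$ be the minimizer, and let $\psi$ be a normalized eigenvector of spin $S_*$ and energy $\E(S_*)$. We may assume $S_*/\Sm\to m\leq1-\delta$. Compare $S_*$ with the smallest spin that is at least $\max(S_*,S_1)$. By (\ref{upper}), $\limsup\E(S_*)\leq I_*(m)$. So the measure $\nu$ of Lemma \ref{lem:limit} is carried by maps that satisfy the hypotheses of Lemma \ref{lem:unstable}.

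Let $\tilde\E=\E+c'\bJ^2/\Sm^2$. A polynomial $G$ in $A(\xi_1),\dots,A(\xi_r)$ changes the total spin by at most its degree. Since $t\to\infty$, minimality gives eventually
\begin{equation}\label{local}
\ip{G\psi}{[\tilde\E,G]\psi}\geq0 .
\end{equation}
By Lemma \ref{lem:limit},
\begin{equation}\label{first}
\Sm\,\ip{G\psi}{[\E,G]\psi}\to i\int\bar G\sum_j\partial_jG\;\delta_{\xi_j}I\,d\nu ,
\end{equation}
and the term with $c'$ does not contribute to this limit. Choose $G=F\,(1\pm iA(\xi))$ with $F$ real. Then (\ref{local}) gives $\int F^2\delta_\xi I\,d\nu=0$. So, almost surely, $\delta_\xi I=0$ for all $\xi$.

Now let $G$ be real, and order its factors so that the operator is self-adjoint. The left side of (\ref{local}) is then $\frac12\langle[G,[\tilde\E,G]]\rangle$. Multiply by $\Sm^2$ and expand with the Leibniz rule. The terms that contain a commutator of two $A$'s also contain a factor $\delta_\xi\E$, and they vanish in the limit. The term with $c'$ is $O(c')$. What remains is
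$$
\int\sum_{j,l}\partial_jG\,\partial_lG\;\delta_{\xi_j}\delta_{\xi_l}I\,d\nu\geq0 .
$$
By approximation this holds for every real $C^1$ function $G$. Add the inequalities for $F\cos\tau A(\xi)$ and $F\sin\tau A(\xi)$, divide by $\tau^2$, and let $\tau\to\infty$. We get $\int F^2\delta_\xi^2I\,d\nu\geq0$ for all $F$. So, almost surely, $\delta^2_\xi I\geq0$ for all $\xi$. This contradicts Lemma \ref{lem:unstable}. \qed

\medskip
{\em Proof of Lemma \ref{lem:unstable}.}
Suppose that $\delta_\xi I=0$ and $\delta_\xi^2I\geq0$ for all smooth $\xi$. By (\ref{var}), this extends to $\xi\in H^1\cap L^\infty$. Take $\xi=u\times X$, where $X\in H^1\cap L^\infty$ is tangent to the sphere at $u$. We obtain
$$
\int\nabla u\cdot\nabla X=0,\qquad q(X,X):=\int\bigl(|\nabla X|^2-|\nabla u|^2|X|^2\bigr)\geq0 .
$$
Thus $u$ is a stable harmonic map, with Neumann conditions if $\Omega$ is a box.

The next step is known for smooth maps \cite{Leung,Chen}. The conformal fields $X_a=\be_a-u^au$ satisfy $\sum_a|X_a|^2=2$ and $\sum_a|\nabla X_a|^2=2|\nabla u|^2$. Hence $\sum_aq(X_a,X_a)=0$, and each $X_a$ is a null vector of $q$. Put $\gamma=\sum_i\partial_iu\otimes\partial_iu$. The harmonic map equation gives
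$$
q(X_a,X)=\int\be_a\cdot(2\gamma-|\nabla u|^2)X .
$$
This vanishes for all $X$, so
\begin{equation}\label{conf}
\gamma=\tfrac12|\nabla u|^2(1-u\otimes u)\quad\text{almost everywhere.}
\end{equation}
In particular $\nabla u$ has rank $0$ or $2$. In a stereographic coordinate $w$ on the sphere, (\ref{conf}) reads $\sum_i(\partial_iw)^2=0$. We show that $u$ must be constant, which contradicts $m<1$.

Let $\Omega$ be a torus. Its longest side has length $1$, and $I(u)\leq4\pi^2(1-m^2)$. So $u$ saturates the Poincar\'e inequality, and
$$
u=\bar u+\sum_{\ell_i=1}(p_i\cos2\pi x_i+p_i'\sin2\pi x_i).
$$
The condition $|u|=1$ forces $|p_i|=|p_i'|$ and $p_i\perp p_i'$, and it makes the planes for different $i$ orthogonal. In $\R^3$ only one $i$ can occur. So $\nabla u$ has rank at most one, and it vanishes by (\ref{conf}).

Let $\Omega$ be a box of dimension $n$, with a vertex at the origin, and suppose that $u$ is not constant. Then $u$ is not constant outside some small ball $B_{r_0}$ about the origin. So the vectors $\int\xi\times u$, with $\xi$ supported outside $B_{r_0}$, span $\R^3$. By the inverse function theorem, if a small perturbation of $u$ changes the mean by $\epsilon$, the mean can be restored by a rotation $e^{\xi\times}$. Here $\xi=O(\epsilon)$ lies in a fixed three-dimensional space of such fields. Minimality now has two consequences.

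First, for $r<r_0$, changing $u$ in $B_r\cap\Omega$ cannot lower its energy by more than $Cr^n$. Second, $u$ is stationary under deformations of $\Omega$ by vector fields tangent to the faces. Indeed, for a deformation of size $\tau$ the correction costs $o(\tau)$, because $\delta_\xi I(u)=0$.

Extend $u$ to $\R^n$ by even reflections. The extension is a stationary harmonic map, as one sees by symmetrizing the variations. It is even in every coordinate and satisfies (\ref{conf}). Comparing in each orthant separately shows that it minimizes the energy in $B_r$ up to $Cr^n$, for small $r$. We prove by induction on $n$ that every map with these properties is constant. We use three results of regularity theory; see \cite{Simon} for background.

(i) A stationary harmonic map into $S^2$ is real analytic if $n=2$ \cite{Helein}. For $n\geq3$ the quantity $r^{2-n}\int_{B_r(x)}|\nabla u|^2$ is monotone in $r$, and the map is analytic near $x$ if it tends to zero. The remaining points form a closed set of zero $(n-2)$-dimensional measure \cite{Evans}. The complement of this set is connected, so a map that is constant near one point is constant.

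(ii) Suppose that a sequence is bounded in $H^1_{\rm loc}$ and minimizes the energy in each ball $B_R$ up to an error that tends to zero. Then a subsequence converges strongly in $H^1_{\rm loc}$ to a locally minimizing map \cite{Luck}. (The proof in \cite[Sec.~2.9]{Simon} allows for these errors without change.)

(iii) The resulting blow-up limits of $u(rx)$, $r\to0$, are homogeneous of degree zero. A blow-up limit of a homogeneous minimizer at $\be_1$ is independent of $x_1$, and it is locally minimizing as a map on $\R^{n-1}$ \cite{SU,Simon}.

We also need one observation. Let $w$ be analytic near a point $p$ of the $x_1$-axis and even in $x_2,\dots,x_n$, with $\sum_i(\partial_iw)^2=0$. Then $w$ is constant near $p$. Indeed, on the subspace $F_j=\{x_{j+1}=\dots=x_n=0\}$ the derivatives $\partial_iw$ with $i>j$ vanish. So $w=w(p)$ on $F_1$. Suppose that this holds on $F_{j-1}$ but not on $F_j$. Then on $F_j$ we have $w=w(p)+x_j^aP(x_1,\dots,x_{j-1})+O(x_j^{a+1})$, with $a\geq1$ and $P\not\equiv0$. This gives $\sum_i(\partial_iw)^2=a^2x_j^{2a-2}P^2+O(x_j^{2a-1})\not\equiv0$, a contradiction.

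For $n=1$, (\ref{conf}) already makes $u$ constant. For $n=2$ we use (i) and the observation. For $n\geq3$, let $u_1$ be a blow-up limit of $u$ at the origin, and let $u_2$ be a blow-up limit of $u_1$ at $\be_1$. Both are even, and both satisfy (\ref{conf}) by strong convergence. By (iii) and the induction hypothesis, $u_2$ is constant. So $u_1$ is analytic near $\be_1$, and it is constant by the observation and (i). So $u$ is analytic near the origin, and it is constant for the same reason. \qed

\section{Extensions and Discussion}

When only one side of a periodic box is long, the analysis can be continued down to $S=0$. The classical minimizers with $m=0$ are then the rotations of one planar spiral. They give rise to a tower of rotational levels, as for antiferromagnets \cite{Anderson,KT}, except that one moment of inertia is negative. The spacing of these levels is $N$ times smaller than the spin-wave energies. To resolve it, we localize near one spiral by a similarity transformation, which moves no eigenvalue. We return to states of definite spin by averaging over rotations, as in \cite{PY}.

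\medskip
{\em Proof of Theorem \ref{thm:tower}.}
Constants may now depend on the cross-section $\Lambda'$. Put $k=2\pi/L$, $\lambda=1-\cos k$, $\theta_x=kx_1$ and $u_0(x)=(\cos\theta_x,\sin\theta_x,0)$. We quantize the spin at $x$ along $u_0(x)$, and redefine
$$
a_x=\bS_x\cdot(-\sin\theta_x,\cos\theta_x,i),\qquad n_x=a_x^*a_x,\qquad\N=\sum_xn_x .
$$
For a pair $b=(x,y)$ let $\Pi_b$ be the singlet projection in this basis. Put $W_b=a_xn_y-a_yn_x$ and $Z_b=a_x-a_y-W_b$. Both have norm $\sqrt2$, and
$$
W_b=\Pi_bW_bn_xn_y,\qquad Z_b=Z_b\Pi_b .
$$
Write $\sum'$ for a sum over the bonds $(x,y)$ with $y=x+\be_1$. Expanding $\bS_x\cdot\bS_y$ in the local frames gives $\Hh:=H/\lambda-N/4=K+V$, where
$$
K=\frac1\lambda\sum_bc_b\Pi_b,\qquad
V=\frac14{\sum}'(a_x-a_x^*)(a_y-a_y^*)+\frac{\sin k}{2\lambda}{\sum}'(W_b+W_b^*).
$$
Here $c_b=\cos k$ for bonds along $\be_1$, and $c_b=1$ otherwise. Let
$$
\hat a_p=N^{-1/2}\sum_xe^{-ip\theta_x}a_x,\qquad\hat n_p=\hat a_p^*\hat a_p,\qquad\|\chi\|_*^2=\ip\chi{(K+\N+1)\chi}.
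$$
We say that an operator $O$ has size at most $\epsilon$ if $|\ip{\chi'}{O\chi}|\leq\epsilon\|\chi'\|_*\|\chi\|_*$. The same bound then holds for each part of $O$ that changes $\N$ by a definite amount. Note that $\|\hat a_p^*\chi\|^2\leq\|\hat a_p\chi\|^2+\|\chi\|^2$, and likewise for any normalized mode.

\begin{lem}\label{lem:bog}
Given $\epsilon>0$, for all large $P$ there is $\rho>0$ such that, for large $L$, on the subspace $\N\leq\rho N$,
\begin{gather}
\N-\sum_{|p|\leq P}\hat n_p\leq\epsilon(K+\N),\qquad\sum_{|p|\leq P}p^2\hat n_p\leq K+\epsilon(K+\N),\label{kin}\\
V=-\frac\N2+\frac14\sum_{|p|\leq P}\omega_p(\hat a_p\hat a_{-p}+\hat a_p^*\hat a_{-p}^*)+R,\label{pot}
\end{gather}
where $R$ has size at most $\epsilon$. The $\omega_p\in[-1,1]$ tend to $1$ for each $p$ as $L\to\infty$ and then $\epsilon\to0$.
\end{lem}

{\em Proof.}
The first inequality is (\ref{low}), applied in the local basis.

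For the second, let $\Gamma=\lambda^{-1}\sum_{|p|\leq P}(1-\cos pk)\hat n_p$, and put $D_b=N^{-1/2}\sum_{|p|\leq P}(e^{ip\theta_x}-e^{ip\theta_y})\hat a_p$. Then
$$
2\lambda\Gamma={\sum}'D_b^*D_b={\sum}'D_b^*(Z_b+W_b).
$$
Separate the two sites of $b$ in $\hat a_p$, and use $\Pi_b(a_x+a_y)=0$. This gives
$$
\|\Pi_b\hat a_p\chi\|\leq\sqrt{\rho N}\,\|\Pi_b\chi\|+CPkN^{-1/2}\|n_x\chi\|,
$$
and hence $\sum'\|\Pi_bD_b\chi\|^2\leq C_P\lambda^2\rho\,\langle K+\N\rangle$ for large $L$. By the Cauchy-Schwarz inequality,
$$
\langle\Gamma\rangle\leq\sqrt{\langle\Gamma\rangle\langle K\rangle/\cos k}+C_P\sqrt\rho\,\langle K+\N\rangle .
$$
This proves (\ref{kin}) for small $\rho$.

For $z\neq x$, exchanging $y$ and $z$ gives $\|n_xn_y\chi\|\leq\|n_xn_z\chi\|+2\|\Pi_{yz}\chi\|$. Average over $z$ in a block of length about $\eta L$ and use (\ref{path}). We get $\sum'n_xn_y\leq C\eta^2K+C\rho\N/\eta$. Since $W_b=\Pi_bW_bn_xn_y$, the last term of $V$ has arbitrarily small size. The hopping terms of $V$ add up to $-\frac12\N+\frac12\sum'(\Pi_b+n_xn_y)$, and this last sum is also small.

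In the pair term $\sum_xa_xa_{x+\be_1}$, replace $a_{x+\be_1}$ by the average of $a_z$ over the slab $1\leq z_1-x_1\leq\eta L$. Telescoping along paths in the slab, we write the difference as $\sum_bU_b(Z_b+W_b)$. Here $U_b=\sum_{x\notin b}c_x(b)a_x$ with $|c_x(b)|\leq1$, and the matrix $c_x(b)$ has at most $C\eta N$ nonzero entries in each row and column. Hence
$$
\sum_b\bigl(\|U_b\chi\|^2+\|U_b^*\chi\|^2\bigr)\leq C\eta N^2\|\chi\|_*^2 .
$$
Since $\sum_b\Pi_b\leq CK/N^2$, the difference has size at most $C\sqrt\eta$. The averaged term is $\sum_p\omega_p\hat a_p\hat a_{-p}$, where $\omega_p$ is the average of $\cos pkj$ over $1\leq j\leq\eta L$. As $|\omega_p|\leq C/(\eta|p|)$, the terms with $|p|>P$ have size at most $C/(\eta\sqrt P)$. Choosing $\eta$, $P$ and $\rho$ in this order proves (\ref{pot}). \qed

\medskip
{\em An auxiliary operator.}
Let $g=e^{-\beta\N}$ and $\hat J_a=N^{-1/2}gJ^ag^{-1}$. Introduce the three modes
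$$
b_1=-\sqrt{2/N}\sum_x\sin\theta_x\,a_x,\qquad b_2=\sqrt{2/N}\sum_x\cos\theta_x\,a_x,\qquad b_3=-i\hat a_0 .
$$
With $\kappa_1=\kappa_2=8^{-1/2}$ and $\kappa_3=\frac12$,
\begin{equation}\label{Jhat}
\hat J_a=\kappa_a(e^\beta b_a+e^{-\beta}b_a^*)+r_a ,
\end{equation}
where $r_a$ is a function of the $n_x$ with $|r_a|\leq\N/\sqrt N$. Let $\M$ be the compression of
$$
g\Hh g^{-1}+\mu\sum_a\hat J_a^*\hat J_a
$$
to the subspace $\N\leq\rho N$.

Put $\N_0=\sum_ab_a^*b_a=\hat n_{-1}+\hat n_0+\hat n_1$. Lemma \ref{lem:bog} gives $V\geq-\N-\epsilon(K+\N)-C$ and $K\geq4(\N-\N_0)-5\epsilon(K+\N)$. For a fixed small $\epsilon$, it follows that $\Hh+2\N_0\geq c(K+\N)-C$. The operator $g\Hh g^{-1}-\Hh$ has size at most $C\beta$. By (\ref{Jhat}), $\sum_a\hat J_a^*\hat J_a\geq c\beta^2\N_0-C\rho\N-C$. We therefore fix $\beta$ small, then $\mu>2$ large, then $\rho$ small. Uniformly in $L$, the operator $\M$ then has bounded size, and
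\begin{equation}\label{coer}
\mathrm{Re}\,\ip\chi{\M\chi}\geq c\|\chi\|_*^2-C\|\chi\|^2 .
\end{equation}

A vector with $\N=n$ is a symmetric function on $\Lambda^n$ that vanishes on the diagonals. Reading it as a step function of the angles, we embed all our spaces in the bosonic Fock space over $L^2(S^1\times\Lambda')$. Let $\mathfrak F$ be the Fock space over the functions of $\theta$ alone. We keep the same symbols for the mode operators on $\mathfrak F$, and put $K_\infty=\sum_pp^2\hat n_p$. Apply (\ref{kin}) at each fixed particle number. It shows that a sequence with bounded $\|\cdot\|_*$ has a convergent subsequence, with limit in the form domain of $K_\infty+\N$ in $\mathfrak F$.

Let $\phi\in\mathfrak F$ contain finitely many particles in finitely many modes, and let $\phi_L$ be its restriction to configurations of distinct sites. Then $K\phi_L\to K_\infty\phi$. Indeed, $\lambda K$ acts as a discrete Laplacian, except that two neighboring particles cannot jump onto each other. By the symmetry of $\phi$, the two missing terms add up to $O(k^2)$, and they occur on a set of measure $O(1/L)$.

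Now use Lemma \ref{lem:bog} with $\epsilon\to0$, at bounded particle number. If $\chi_L\to\chi$ and $\|\chi_L\|_*$ is bounded, we find $\ip{\phi_L}{\M\chi_L}\to\ip\phi{\M_\infty\chi}$, and likewise for the adjoints. The operator $\M_\infty$ is defined by the closed sectorial form
$$
\M_\infty=K_\infty-\frac\N2+\frac14\sum_p\bigl(e^{2\beta}\hat a_p\hat a_{-p}+e^{-2\beta}\hat a_p^*\hat a_{-p}^*\bigr)+\mu\sum_a\hat J_a^*\hat J_a ,
$$
where $\hat J_a$ is given by (\ref{Jhat}) without $r_a$. The pair sum converges on the form domain because $\sum_{p\neq0} p^{-2}<\infty$. By (\ref{coer}) and the compactness just noted, the resolvents converge in norm, when extended by zero.

In terms of sine and cosine modes, $\M_\infty$ is a sum of commuting one-mode operators. For $|p|\geq2$ these are conjugates by $g$ of oscillators with frequency $|p|\sqrt{p^2-1}$. For the modes $b_a$ they are, up to constants,
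$$
\alpha_a\hat J_a^2+\mu\hat J_a^*\hat J_a,\qquad\alpha=(2,2,-1),\qquad[\hat J_a,\hat J_a^*]=\gamma_a:=2\kappa_a^2\sinh2\beta .
$$
For small $\beta$, the operators $\M_\infty$ and $\M_\infty^*$ therefore have centered Gaussian eigenvectors $\Phi$ and $\Phi'$ with a common real eigenvalue $z_\infty$. They satisfy
\begin{equation}\label{vac}
\hat J_a\Phi=0,\qquad\mu\hat J_a\Phi'=-\alpha_a\hat J_a^*\Phi',\qquad\M_\infty^*\hat J_a^*\Phi'=(z_\infty+\mu\gamma_a)\hat J_a^*\Phi' .
\end{equation}
Two such Gaussians are never orthogonal, and we normalize $\ip{\Phi'}\Phi=1$. The raising operators of all the modes, applied to $\Phi'$, generate a total set of eigenvectors of $\M_\infty^*$. Hence $z_\infty$ is an algebraically simple eigenvalue of $\M_\infty$, and all other eigenvalues lie in $[z_\infty+c,\infty)$.

It follows that $\M$ has a simple eigenvalue $z_L\to z_\infty$, with right and left eigenvectors $\Phi_L\to\Phi$ and $\Phi_L'\to\Phi'$. We normalize $\ip{\Phi_L'}{\Phi_L}=1$. Both are bounded in $\|\cdot\|_*$, by (\ref{coer}). We need two more properties.

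First, (\ref{coer}) persists under conjugation by $e^{\sigma\N}$ for small $\sigma>0$. So $\N$ has bounded mean in the state $e^{\sigma\N}\Phi_L'$, and this implies $\|e^{\sigma\N}\Phi_L'\|\leq C$. In particular, $\Phi_L'$ is exponentially small in $N$ near the cutoff $\N=\rho N$.

Second, $\M$ commutes with the reflection $x_1\to-x_1$ followed by the spin rotation by $\pi$ about $\be_1$. It also commutes with the translation by $L/2$ followed by the rotation by $\pi$ about $\be_3$. The vectors $\Phi_L$ and $\Phi_L'$ have the same eigenvalues under these symmetries, and each $\hat J_a$ is odd under one of them. Hence
\begin{equation}\label{sym}
\ip{\hat J_a\Phi_L'}{\Phi_L}=0 .
\end{equation}

\medskip
{\em Location of the levels.}
Fix $S$, and consider multiplets of spin $S$ on which $\Hh$ has an eigenvalue $E$ with $\limsup E\leq z_\infty$. Couple such a multiplet to an auxiliary spin $S$, with matrices $\Sigma_a$, to form a unit vector $\Psi$ with $(J^a+\Sigma_a)\Psi=0$.

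Apply Lemma \ref{lem:limit} to a basis of the multiplet and average. The limiting measure is rotation invariant, and it is carried by maps with $\bar u=0$ and $I(u)\leq4\pi^2$. As in the proof of Lemma \ref{lem:unstable}, these maps are the rotations of $u_0$. So the event $\N\leq\rho N/4$ has probability bounded away from zero in $\Psi$. Therefore $\phi=g\Psi/\|g\Psi\|$ is exponentially small on $\N>\rho N/2$.

From now on we cut $\phi$ off at $\N=\rho N$ and omit exponentially small errors. Since $\hat J_a\phi=-N^{-1/2}\Sigma_a\phi$,
\begin{equation}\label{eig}
(\M-E)\phi=-\mu N^{-1/2}\sum_a\hat J_a^*\Sigma_a\phi .
\end{equation}
By (\ref{coer}), $E$ and $\|\phi\|_*$ are bounded. Along a subsequence, $\phi$ converges to an eigenvector of $\M_\infty$. Hence $E\to z_\infty$ and $\phi\to\Phi\otimes v$ with $v\neq0$.

Let $v_L=\ip{\Phi_L'}\phi\in\mathbb C^{2S+1}$, and write $\phi=\Phi_L\otimes v_L+N^{-1/2}\phi_1$. Pairing (\ref{eig}) with $\Phi_L'$ and using (\ref{sym}), we get
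\begin{equation}\label{shift}
N(E-z_L)v_L=\mu\sqrt N\sum_a\Sigma_a\ip{\hat J_a\Phi_L'}{\phi}=\mu\sum_a\Sigma_a\ip{\hat J_a\Phi_L'}{\phi_1}.
\end{equation}
In particular, $\sqrt N(E-z_L)$ is bounded. Moreover,
$$
(\M-E)\phi_1=-\mu\sum_a\hat J_a^*\Sigma_a\phi+\sqrt N(E-z_L)\,\Phi_L\otimes v_L .
$$
The right side is bounded in the norm dual to $\|\cdot\|_*$. It follows that $\|\phi_1\|_*$ is bounded. Otherwise, by (\ref{coer}), a subsequence of $\phi_1/\|\phi_1\|$ would converge to an eigenvector of $\M_\infty$ with eigenvalue $z_\infty$ that is orthogonal to $\Phi'$.

Pass to a subsequential limit of $\phi_1$, and pair the limiting equation with $\hat J_a^*\Phi'$. By (\ref{vac}) this gives $\ip{\hat J_a^*\Phi'}{\phi_1}=-\Sigma_av$, and hence $\mu\ip{\hat J_a\Phi'}{\phi_1}=\alpha_a\Sigma_av$. The terms $r_a$ contribute $O(N^{-1/2})$ to (\ref{shift}). We conclude that
\begin{equation}\label{rotor}
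N(E-z_L)\,v\to\sum_a\alpha_a\Sigma_a^2\,v=\bigl(2S(S+1)-3\Sigma_3^2\bigr)v .
\end{equation}
So every limit point of $N(E-z_L)$ is at least $2S-S^2$, with equality if $\Sigma_3^2v=S^2v$. To prove (\ref{tower}), it remains to find multiplets that attain this value.

\medskip
{\em Existence of the levels.}
Let $P_0$ be the projection onto the singlets. Multiply the eigenvalue equation for $\Phi_L'$ by $P_0g$. Since $P_0g\hat J_a^*=N^{-1/2}P_0J^ag=0$, the vector $(\Hh-\bar z_L)P_0g\Phi_L'$ is exponentially small. We claim that $\|P_0g\Phi_L'\|\geq cN^{-3/2}$.

Let $\chi_0$ be the product state with $\N=0$, and write $P_0$ as the average of the spin rotations $U(\vartheta)=e^{i\vartheta\cdot\bJ}$ over $|\vartheta|\leq\pi$, with Haar measure. The vector $gU(\vartheta)\chi_0$ is a product state of norm at most $e^{-cN|\vartheta|^2}$. For fixed $\vartheta$, the vector $U(\vartheta/\sqrt N)\chi_0$ converges to the coherent state $\exp(i\sum_a\kappa_a\vartheta_a(b_a+b_a^*))\chi_0$. By dominated convergence, $N^{3/2}gP_0\chi_0$ tends to a nonzero multiple of
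$$
\exp\Bigl(-\tfrac12e^{-2\beta}\sum_ab_a^{*2}\Bigr)\chi_0 .
$$
This is a centered Gaussian, so it is not orthogonal to $\Phi'$. The claim follows.

As $\Hh$ is self-adjoint, it has a singlet eigenvector $\psi_0$ whose eigenvalue is exponentially close to $z_L$. We take $\psi_0$ to be an eigenvector of the translation by $\be_1$, with eigenvalue $\tau_0$.

For $S\geq1$ put $F=(\Sm^{-1}\sum_xe^{i\theta_x}S^+_x)^S$, where $S_x^+=S_x^1+iS_x^2$. Then $F\psi_0$ is a highest weight vector of spin $S$, with translation eigenvalue $\tau_0e^{\pm ikS}$. By Lemma \ref{lem:limit}, its norm is bounded away from zero. The spirals are critical points of $I$, so (\ref{first}) shows that the mean of $\Hh$ in this state is $z_\infty+o(1)$. Hence there is a multiplet with the same spin and translation eigenvalue, and with $\limsup E\leq z_\infty$.

The translation by $\be_1$ followed by the rotation by $k$ about $\be_3$ commutes with $g$ and $\M$. Since $v_L\neq0$ for the singlet $\psi_0$, its eigenvalue on $\Phi_L'$ is $\tau_0$. For the new multiplet, the same symmetry gives $e^{ik\Sigma_3}v_L=e^{\pm ikS}v_L$. So $\Sigma_3^2v=S^2v$, and (\ref{rotor}) gives $N(E-z_L)\to2S-S^2$. As $\lambda\sim2\pi^2/L^2$, this proves (\ref{tower}). The last statement of Theorem \ref{thm:tower} follows from (\ref{tower}) for $S\leq S_0+1$ and from Theorem \ref{thm:main} for larger $S$. \qed

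\medskip
We close with the limits of these results and two applications. The constant $S_0$ comes from a compactness argument, and we have no numerical value for it. We have not determined the order of the levels below $S_0$ for free cubes in $d\geq2$, or for tori with comparable sides in $d\geq2$. Equation (\ref{rotor}) suggests that this order depends on the moments of inertia of the classical minimizer with $m=0$. We do not know this minimizer for a free cube in $d\geq3$.

For $s=\frac12$, the operator $-H$ generates the symmetric exclusion process. Theorem \ref{thm:main} then says that, on every box, the slowest decay rate in the representation $(N-n,n)$ of the symmetric group increases strictly with $n$, for $n\leq N/2-S_0$.

The diagonalization scheme proposed in \cite{NS} also carries over to all dimensions. If $\Sm-n\geq S_0$ and $E(\Sm-n)\geq E$, then every eigenvalue of $H$ below $E$ belongs to one of the $n$ largest values of the total spin.

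\end{document}
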